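# Sparsest Cut with General Demands: an $O(\sqrt{\log r})$-Approximation in Close-to-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give an $O(\sqrt{\log r})$-approximation algorithm for the sparsest cut problem with general demands that runs in time close to linear. For a graph with $m$ edges and $k$ demand pairs on $r$ terminals, and for every $0<\varepsilon\le1$, it achieves ratio $O(\sqrt{\log r}/\varepsilon)$ in time $\widetilde O((m+k)r^{\varepsilon})$. For fixed $\varepsilon$ this matches the best ratio known in polynomial time and the integrality gap of the Goemans–Linial relaxation. Earlier algorithms with comparable running time had ratio at least logarithmic.

The main tool is a rounding procedure made of polylogarithmically many shortest-path computations. It replaces a Gaussian process by the average of its upper and lower Lipschitz envelopes, and it is analyzed with the Gaussian Poincaré inequality. This also gives a short proof of the theorem of Chang, Naor, and Ren that $n$-point metrics of negative type embed into Euclidean space with distortion $O(\sqrt{\log n})$.

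## 1 Introduction

An instance of the *generalized sparsest cut* problem consists of a connected undirected graph $G=(V,E,u)$, with $n$ vertices and $m$ edges, and a demand graph $D$ on $V$ with $k\ge1$ weighted edges. The endpoints of the demand edges are the *terminals*. We denote their set by $R$ and put $r=|R|$. For $S\subseteq V$, let $u(S)$ and $D(S)$ be the capacity and the demand that cross $S$. The goal is to find a cut whose *sparsity* $u(S)/D(S)$ is close to

$$\phi^*=\min_{S:\,D(S)>0}\frac{u(S)}{D(S)}.$$

Unit demands between all pairs give the *uniform* sparsest cut problem. Throughout, capacities and demands are positive integers bounded by a polynomial in $n$, and $\widetilde O(\cdot)$ hides powers of $\log n$.

### 1.1 Previous Work on Sparsest Cut

Leighton and Rao [17] obtained an $O(\log n)$-approximation for uniform demands from multicommodity flows. Linial, London, and Rabinovich [18] and Aumann and Rabani [6] extended this to ratio $O(\log r)$ for general demands, using Bourgain's embedding [9].

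Better ratios come from the semidefinite relaxation of Goemans and Linial. Arora, Rao, and Vazirani [5] proved that it gives $O(\sqrt{\log n})$ for uniform demands. General demands are harder, because demand pairs can lie at many different distance scales. Chawla, Gupta, and Räcke [11] reached $O(\log^{3/4}r)$, and Arora, Lee, and Naor [4] reached $O(\sqrt{\log r}\log\log r)$. Chang, Naor, and Ren [10] finally obtained $O(\sqrt{\log n})$, which matches the integrality gap proved by Naor and Young [20]. All these algorithms first solve a semidefinite program with a cubic number of triangle inequalities.

### 1.2 Fast Approximation Algorithms for Sparsest Cut

For uniform demands, semidefinite quality has long been available at close to the cost of a maximum flow computation. Building on [15, 3], Sherman [24] achieved ratio $O(\sqrt{\log n/\varepsilon})$ with $\widetilde O(n^\varepsilon)$ such computations.

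Mądry [19] pointed out that this progress had left general demands behind. He gave the first polylogarithmic approximation for them in close-to-linear time, by reducing cut-based problems to trees. He also noted that his ratio depends on $n$, whereas the slower algorithms depend only on $r$. Later tree constructions run in nearly-linear time and give ratio $O(\log^4n)$ [22, 21], and then $O(\log^2n\log\log n)$ [14, 1]. The multicommodity flow algorithm of Haeupler, Hershkowitz, Li, Roeyskoe, and Saranurak [13] estimates $\phi^*$ within $O_\varepsilon(\log r)$ in time $(m+k)^{1+\varepsilon}$.

Neither approach can go below a logarithm. Tree representations lose $\Omega(\log n)$ on grids, and the flow relaxation loses $\Omega(\log n)$ on expanders.

### 1.3 Our Contribution

We show that, for general demands, close-to-linear running time costs only a constant factor over the best known approximation ratio.

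**Theorem 1.1.** *For every $0<\varepsilon\le1$ there is a randomized algorithm that runs in time $\widetilde O((m+k)r^\varepsilon)$ and, with high probability, finds a cut of sparsity $O(\sqrt{\log r}/\varepsilon)\cdot\phi^*$. The hidden constants do not depend on $\varepsilon$.*

For fixed $\varepsilon$, the time is close to linear and the ratio is $O(\sqrt{\log r})$. The parameter may also vary with the input. Taking $\varepsilon=\min\{1,\log\log n/\log r\}$ gives nearly-linear time, with a better ratio than the tree constructions above. Figure 1 collects these bounds.

| Algorithm | Approximation ratio | Running time |
|---|---|---|
| Flow rounding [18, 6], see [19] | $O(\log r)$ | $\widetilde O(n^2)$ |
| Arora–Lee–Naor [4] | $O(\sqrt{\log r}\log\log r)$ | polynomial |
| Chang–Naor–Ren [10] | $O(\sqrt{\log n})$ | polynomial |
| Mądry [19], fixed $j\ge1$ | $\log^{(1+o(1))j}n$ | $\widetilde O(m+k+n^{1+1/(2^j-1)})$ |
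| Tree cut sparsifiers [14, 1] | $O(\log^2n\log\log n)$ | $\widetilde O(m+k)$ |
| Haeupler et al. [13], value only | $O_\varepsilon(\log r)$ | $(m+k)^{1+\varepsilon}$ |
| this paper | $O(\sqrt{\log r}/\varepsilon)$ | $\widetilde O((m+k)r^\varepsilon)$ |
| this paper | $O(\sqrt{\log r}+\log^{3/2}r/\log\log n)$ | $\widetilde O(m+k)$ |

*Figure 1: Algorithms for sparsest cut with general demands.*

We do not obtain ratio $O(\sqrt{\log r})$ and nearly-linear time simultaneously for all $r$. Our dependence on $\varepsilon$ is also weaker than the $1/\sqrt\varepsilon$ that Sherman obtains for uniform demands.

### 1.4 Overview of Our Techniques

We work with vectors $v_x$ on the terminals and lengths on the edges. The only constraint is $\|v_x-v_y\|^2\le d(x,y)$, where $d$ is the shortest-path metric. The vectors are never written down. We only sample the Gaussian process $g(x)=\langle\xi,v_x\rangle$.

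**Rounding.** Fix a distance scale $\Delta$ and consider the $\lambda$-Lipschitz function

$$f^+(z)=\max_y\big(g(y)-\lambda d(z,y)\big),\qquad \lambda\approx\sqrt{(\log r)/\Delta}.$$

One run of Dijkstra's algorithm computes it. For a terminal $z$, a union bound places the maximizer $y$ within distance $O(\Delta)$ of $z$. The gradient of $f^+(z)-g(z)$ with respect to $\xi$ is $v_y-v_z$, so the Gaussian Poincaré inequality bounds its variance by $O(\Delta)$. Its mean may be large. Averaging $f^+$ with the corresponding lower envelope makes the error an odd function of $\xi$, so the mean vanishes. The average is thus Lipschitz and within about $\sqrt\Delta$ of $g$.

This argument takes the place of the chaining argument of [5]. That argument also applies Gaussian concentration to a maximum over a ball, as is explicit in Rothvoss's exposition [23].

To handle all scales at once, we let $y$ range over a random sample of terminals and replace $\log r$ by the local growth rate of balls. These rates telescope over the scales. Their use in embeddings goes back to measured descent [16], and Chang, Naor, and Ren [10] discovered that they can be combined with the square-root bound of [5].

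**Solving the relaxation.** The largest of $\widetilde O(r^\varepsilon)$ Gaussian projections determines every squared distance within a factor $O(1/\varepsilon)$. The constraints for all pairs therefore reduce to a flow problem with $\widetilde O(r^\varepsilon)$ commodities, each running between two sets of terminals. We use this flow problem as the oracle in a primal-dual scheme in the style of Arora and Kale [3], with a trace-power potential as in [2]. A tree cut sparsifier bounds the width of the scheme, and its polylogarithmic quality affects only the running time.

### 1.5 Outline of the Paper

Section 2 lists the tools we use. Section 3 defines the relaxation and states our two technical theorems. Section 4 derives Theorem 1.1 and the embedding theorem from them. Sections 5 and 6 prove the two theorems, and Appendix A supplies a flow subroutine.

## 2 Preliminaries

We assume that $n$ exceeds a sufficiently large constant, and $\log$ is to base two. "With high probability" means with probability $1-n^{-C}$ for any desired constant $C$. We write $u(E)$ for the total capacity.

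For lengths $\ell:E\to\mathbb R_{\ge0}$, let $d_\ell$ be the shortest-path metric and let $\mathrm{vol}(\ell)=\sum_eu_e\ell_e$.

### 2.1 Routability

For a weighted graph $H$, let $H(S)$ be the weight crossing $S$. A graph $H$ on $R$ is *routable* if its edges, regarded as demands, can be routed simultaneously in $G$ within the capacities. In that case $H(S)\le u(S)$ for all $S$.

### 2.2 Congestion Approximators

**Theorem 2.1** ([22, 25, 21]). *Let $G$ be connected, with polynomially bounded integer capacities. For some $h,\alpha=\log^{O(1)}n$, the following can be done in $\widetilde O(m)$ time with high probability.*

*(i) Compute a laminar family $\mathcal S$ of proper subsets of $V$, of depth at most $h$ and containing all singletons. Given any $b\in\mathbb R^V$ with zero sum, one can then find in $\widetilde O(m)$ time a flow routing $b$ with congestion at most $\alpha\max_{S\in\mathcal S}|b(S)|/u(S)$.*

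*(ii) Given disjoint $A,B\subseteq V$, compute a feasible $A$–$B$ flow and an $A$–$B$ cut whose capacity is at most twice the value of the flow.*

We also apply this theorem to contractions of $G$. Padding them with pendant vertices keeps the failure probability polynomially small in $n$.

Let $T$ be the tree of $\mathcal S$. Its leaves are $V$, and the edge above $S$ has weight $u(S)\ge1$. We write $L_H$ for the Laplacian of $H$.

**Fact 2.2.** *(a) Every $S\subseteq V$ extends to a set $S'$ of nodes of $T$ with $T(S')\le\alpha u(S)$. (b) Every routable $H$ satisfies $L_H\preceq2hL_T$.*

*Proof.* For (a), take a maximum flow in $T$ from the leaves in $S$ to the other leaves. Its demand vector can be routed in $G$ with congestion $\alpha$, so its value is at most $\alpha u(S)$. Let $S'$ be a minimum cut. For (b), apply Cauchy–Schwarz along the tree path of each edge of $H$. These paths have at most $2h$ edges, and they load the edge above $S$ by $H(S)\le u(S)$. ∎

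### 2.3 Gaussian Labelings

A *labeling* is a family $v=(v_x)$ of vectors in a Euclidean space. A *sample* of $v$ is the function $g(x)=\langle\xi,v_x\rangle$, where $\xi$ is a standard Gaussian vector. The *energy* of $v$ on a weighted graph $H$ is

$$\mathcal E_H(v)=\sum_{xy\in H}H_{xy}\|v_x-v_y\|^2 .$$

This is the mean of $g^\top L_Hg$, whose variance is at most $2\mathcal E_H(v)^2$. By the median of means, $O(\log n)$ samples give an estimate in $[\mathcal E_H(v)/2,\mathcal E_H(v)]$ with high probability.

We use three standard results.

- The Gaussian Poincaré inequality [8]: $\mathrm{Var}\,\theta(\xi)\le\mathbb E\|\nabla\theta(\xi)\|^2$ for every Lipschitz function $\theta$.
- The Lieb–Thirring inequality [7]: $\mathrm{tr}(AB)^p\le\mathrm{tr}(A^pB^p)$ for $A,B\succeq0$ and integers $p\ge1$.
- Laplacian solvers [27]: in nearly-linear time one can apply a symmetric matrix $Z$ with $(1-\delta)L^+\preceq Z\preceq(1+\delta)L^+$, for any inverse polynomial $\delta$.

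### 2.4 Counting Terminals in Balls

Given lengths $\ell$, let $N(z,t)$ be the number of terminals within distance $t$ of $z$.

**Theorem 2.3** (Cohen [12]). *In $\widetilde O(m)$ time one can build a structure that answers queries in $\widetilde O(1)$ time with estimates $\widetilde N(z,t)$. With high probability, $N(z,t)\le\widetilde N(z,t)\le2N(z,t)$ for all $z$ and $t$.*

## 3 Dominating Lengths and Fast Approximation

**Definition 3.1.** Lengths $\ell$ *dominate* a labeling $v$ if $\|v_x-v_y\|^2\le d_\ell(x,y)$ for all terminals $x,y$.

For a cut $S$, take $v$ to be the indicator of $S$, and take $\ell$ to be the indicator of the edges crossing $S$. Then $\ell$ dominates $v$, and $\mathrm{vol}(\ell)/\mathcal E_D(v)$ is the sparsity of $S$. So minimizing this ratio relaxes our problem. The first theorem quickly finds a solution whose ratio is $O(\phi^*/\varepsilon)$.

**Theorem 3.2.** *For $0<\varepsilon\le1$, in time $\widetilde O((m+k)r^\varepsilon)$ one can compute lengths $\ell$ and a sampler for a labeling $v$ such that, with high probability,*

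*(i) $\ell$ dominates $v$, and $\mathrm{vol}(\ell)=O(1/\varepsilon)$;*

*(ii) $\mathcal E_D(v)=\Omega(1/\phi^*)$, and $\|v_x-v_y\|^2\le n$ for all terminals $x,y$.*

*Each sample takes time $\widetilde O((m+k)r^\varepsilon)$.*

The second theorem turns any dominated labeling into a Lipschitz map. It does not look at the demands.

**Theorem 3.3.** *There are absolute constants $c_0,C_0>0$ with the following property. Let $\ell$ dominate $v$, and let $0<a\le b$. Given ball estimates as in Theorem 2.3 and one sample of $v$, one can compute in time $\widetilde O(m\log(2b/a))$ a random map $F$ from $V$ to a Euclidean space such that*

*(i) always, $\|F(z)-F(z')\|\le C_0\sqrt{\log r}\;\ell_e$ for every edge $e=zz'$;*

*(ii) for any terminals $x,y$ with $a\le\|v_x-v_y\|^2\le b$,*
$$\Pr\big[\|F(x)-F(y)\|\ge c_0\|v_x-v_y\|^2\big]\ge c_0 .$$

## 4 Applications

### 4.1 Generalized Sparsest Cut Problem

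*Proof of Theorem 1.1.* Obtain $\ell$ and $v$ from Theorem 3.2. Since $\phi^*\le u(E)$, the energy $\mathcal E_D(v)$ is at least an inverse polynomial in $n$. Hence, for a suitable $a=n^{-O(1)}$, the demand pairs with $\|v_x-v_y\|^2\ge a$ carry energy $\mathcal E'\ge\mathcal E_D(v)/2$.

Apply Theorem 3.3 with this $a$ and $b=n$. Let $f(z)=\langle\zeta,F(z)\rangle$ for an independent standard Gaussian vector $\zeta$, and put

$$X=\sum_{xy\in D}D_{xy}|f(x)-f(y)|,\qquad Y=\sum_{zz'\in E}u_{zz'}|f(z)-f(z')|.$$

Each of the pairs above satisfies $|f(x)-f(y)|\ge\frac{c_0}2\|v_x-v_y\|^2$ with probability at least $c_0/2$. Let $W$ be the total energy of the pairs for which this happens. Then $0\le W\le\mathcal E'$ and $\mathbb EW\ge c_0\mathcal E'/2$. So with probability at least $c_0/4$ we have $W\ge c_0\mathcal E'/4$, and therefore $X\ge c_0^2\mathcal E'/8$.

On the other hand, $\mathbb EY\le C_0\sqrt{\log r}\,\mathrm{vol}(\ell)$. By Markov's inequality, $Y$ exceeds $8/c_0$ times this bound with probability at most $c_0/8$. Thus, with probability at least $c_0/8$,

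$$\frac YX=O(\sqrt{\log r})\cdot\frac{\mathrm{vol}(\ell)}{\mathcal E_D(v)}=O(\sqrt{\log r}/\varepsilon)\cdot\phi^*.$$

The quantities $Y$ and $X$ are the integrals over $t$ of $u(\{f>t\})$ and $D(\{f>t\})$. So some level set of $f$ has sparsity at most $Y/X$, and sorting finds it in time $\widetilde O(m+k)$. We repeat the rounding $O(\log n)$ times and keep the best cut. ∎

### 4.2 Metrics of Negative Type

A metric has *negative type* if it can be written as $d(x,y)=\|v_x-v_y\|^2$. Subsets of $\ell_1$ are examples. The next statement is the theorem of [10], and only its proof is new.

**Corollary 4.1.** *Every $n$-point metric of negative type embeds into Euclidean space with distortion $O(\sqrt{\log n})$.*

*Proof.* Apply Theorem 3.3 to the complete graph with $\ell=d$, $R=V$, exact ball sizes, and an interval $[a,b]$ containing all nonzero distances. View $F(x)$ as a vector-valued random variable with the $L_2$ norm. Then the distance between $F(x)$ and $F(y)$ lies between $c_0^{3/2}d(x,y)$ and $C_0\sqrt{\log n}\,d(x,y)$. ∎

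## 5 Proof of Theorem 3.3

Write $d=d_\ell$, let $g$ be the given sample of $v$, and put $K=2^{12}$. A *scale* is a power of two $\Delta$ with $a/2\le K\Delta\le b$. For a terminal $x$, let $\nu(x,t)=\log\widetilde N(x,t)$.

### 5.1 Construction of the Map $F$

The map has two kinds of coordinates.

**Distance coordinates.** These are Bourgain's [9]. For $j=1,\dots,\lfloor\log r\rfloor+1$, form $A_j$ by keeping each terminal independently with probability $2^{-j}$. Define

$$F_j(z)=\min\{d(z,A_j),\,b\}.$$

**Classes.** Call a terminal $x$ *growing at scale $\Delta$* if $\nu(x,K\Delta/2)-\nu(x,\Delta)\ge3$. For such an $x$, let $s\in\{1,2,4,\dots\}$ be the smallest value with

$$\nu(x,2^i\Delta)\le\nu(x,\Delta)+s2^i\qquad\text{for all }i\ge1,\tag{1}$$

and let $q=\lfloor\nu(x,\Delta)/s\rfloor$. A *class* is the nonempty set $Y$ of all growing terminals that share a triple $(\Delta,s,q)$. Since $0\le\nu\le\log r+1$, only $O(\log\log(2r))$ values of $i$ matter in (1), and each scale has $O(\log r)$ classes.

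**Envelope coordinates.** Fix a class $Y$ with triple $(\Delta,s,q)$. Form $A$ by keeping each terminal of $R$ independently with probability $\min\{1,8\cdot2^{-qs}\}$. Put $\lambda=16\sqrt{s/\Delta}$ and define

$$f^{\pm}(z)=\max_{y\in A}\big(\pm g(y)-\lambda d(z,y)\big),\qquad f=\tfrac12(f^+-f^-).$$

If $A$ is empty, set $f=0$. In either case $f$ is $\lambda$-Lipschitz. The class contributes the complex coordinate

$$F_Y(z)=\Delta\,\psi(z)\exp\!\Big(\frac{\mathrm i\,f(z)}{\sqrt{K\Delta}}\Big),\qquad \psi(z)=\max\Big\{0,\;1-\frac{2d(z,Y)}{\Delta}\Big\}.$$

Each of $F_j$, $f^+$, $f^-$, and $\psi$ takes one multi-source shortest-path computation. This gives the stated running time.

### 5.2 The Lipschitz Bound

Say that a class $Y$ of scale $\Delta$ is *near* a vertex $z$ if $d(z,Y)\le3\Delta/4$.

**Lemma 5.1.** *For every vertex $z$, the values $s$ of all classes near $z$, over all scales, sum to $O(\log r)$.*

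*Proof.* Let $\beta(t)=\log\max\{1,N(z,t)\}$. This function is nondecreasing, with values in $[0,\log r]$. Put

$$\gamma(\Delta)=\sum_{i\ge1}2^{-i}\big(\beta(2^{i+1}\Delta)-\beta(\Delta/4)\big).$$

Summing over the powers of two $\Delta$ and telescoping gives

$$\sum_\Delta\gamma(\Delta)\le\sum_{i\ge1}2^{-i}(i+3)\log r=5\log r.$$

Let $x$ belong to a class $(\Delta,s,q)$ and satisfy $d(z,x)\le3\Delta/4$. Comparing balls around $x$ and $z$, we get for all $i\ge1$

$$\nu(x,2^i\Delta)-\nu(x,\Delta)\le1+\beta(2^{i+1}\Delta)-\beta(\Delta/4).\tag{2}$$

The minimality of $s$ now gives $s\le1+2\gamma(\Delta)$. Since $x$ is growing, (2) with $i=11$ gives $\gamma(\Delta)\ge2^{-10}$. Hence $s\le K\gamma(\Delta)$.

Next, $\nu(x,\Delta)\le1+\beta(2\Delta)$. By (1), we also have $\beta(2\Delta)\le\nu(x,4\Delta)\le\nu(x,\Delta)+4s$. So, for given $z$, $\Delta$, and $s$, the number $\nu(x,\Delta)$ lies in a fixed interval of length at most $5s$. This leaves at most six values of $q$.

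Since $s$ ranges over powers of two, the classes of scale $\Delta$ near $z$ contribute at most $12K\gamma(\Delta)$. Summing over $\Delta$ proves the lemma. ∎

*Proof of Theorem 3.3(i).* Fix an edge $e=zz'$. Each distance coordinate changes by at most $\ell_e$, and there are $O(\log r)$ of them.

A coordinate $F_Y$ vanishes at both ends unless $Y$ is near $z$ or near $z'$. Since $\psi$ is $(2/\Delta)$-Lipschitz and $f$ is $\lambda$-Lipschitz,

$$|F_Y(z)-F_Y(z')|\le\Big(2+\frac{\Delta\lambda}{\sqrt{K\Delta}}\Big)\ell_e\le3\sqrt s\,\ell_e.$$

By Lemma 5.1, the squares of these changes sum to $O(\log r)\,\ell_e^2$. ∎

### 5.3 Accuracy of the Envelopes

The following lemma is the core of the rounding.

**Lemma 5.2.** *Let $Y$ be a class of scale $\Delta$, and let $w$ be a terminal with $d(w,Y)\le\Delta/2$. Then*

$$\Pr\big[\,|f(w)-g(w)|>\tfrac14\sqrt{K\Delta}\,\big]\le0.04 .$$

*Proof.* Choose $x\in Y$ with $d(w,x)\le\Delta/2$. Let $\mathcal H$ be the event that $A$ contains a terminal within distance $\Delta$ of $x$. There are at least $2^{qs}/2$ such terminals, so $\Pr[\mathcal H]\ge1-e^{-4}$.

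*The maximizer is close to $w$.* Fix a set $A$ for which $\mathcal H$ holds, and pick $y_0\in A$ with $d(w,y_0)\le3\Delta/2$. Let $y^\pm$ be maximizers in the definition of $f^\pm(w)$.

Consider $y\in A$ at distance $t\in(2^i\Delta,2^{i+1}\Delta]$ from $w$, where $i\ge2$. If $y=y^+$, then

$$g(y)-g(y_0)\ge\lambda(t-3\Delta/2)\ge\lambda t/2 .$$

By domination, the left side is a centered Gaussian of variance at most $d(y,y_0)\le2t$. So this happens with probability at most $\exp(-\lambda^2t/16)\le\exp(-16s2^i)$.

All such $y$ lie within distance $2^{i+2}\Delta$ of $x$. By (1) and $\nu(x,\Delta)<(q+1)s$, their expected number in $A$ is at most

$$8\cdot2^{-qs}\cdot2^{\nu(x,\Delta)+4s2^i}\le2^{3+s+4s2^i}\le\exp(4s2^i).$$

Taking expectations over both $A$ and $g$, we obtain

$$\mathbb E\big[d(w,y^+)\mathbf 1_{\mathcal H}\big]\le4\Delta+\sum_{i\ge2}2^{i+1}\Delta\,e^{-12\cdot2^i}\le5\Delta.\tag{3}$$

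By symmetry, the same bound holds for $y^-$.

*The error is small.* For fixed nonempty $A$, regard $\theta=f(w)-g(w)$ as a function of the Gaussian vector $\xi$. Replacing $\xi$ by $-\xi$ exchanges $f^+$ and $f^-$. Hence $\theta$ is odd and has mean zero. It is also Lipschitz, and almost everywhere

$$\nabla\theta=\tfrac12(v_{y^+}-v_w)+\tfrac12(v_{y^-}-v_w).$$

By domination, $\|\nabla\theta\|^2\le\frac12\big(d(w,y^+)+d(w,y^-)\big)$. Apply the Poincaré inequality for each $A$, and then use (3). This gives $\mathbb E[\theta^2\mathbf 1_{\mathcal H}]\le5\Delta$. By Markov's inequality, the probability in the lemma is at most $e^{-4}+80/K<0.04$. ∎

### 5.4 Separating a Pair

*Proof of Theorem 3.3(ii).* Choose the scale $\Delta$ with $K\Delta\le\|v_x-v_y\|^2<2K\Delta$. It suffices to find one coordinate that differs at $x$ and $y$ by $\Omega(\Delta)$ with constant probability.

*Case 1: $x$ is growing at scale $\Delta$.* Let $Y$ be its class, so that $\psi(x)=1$. If $\psi(y)=0$, then $|F_Y(x)-F_Y(y)|=\Delta$.

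Otherwise Lemma 5.2 applies to both $x$ and $y$. The variable $(g(x)-g(y))/\sqrt{K\Delta}$ is a centered Gaussian with variance in $[1,2]$. Its absolute value lies in $[1,2]$ with probability at least $1/4$. Thus, with probability at least $1/4-0.08$,

$$\frac{|f(x)-f(y)|}{\sqrt{K\Delta}}\in\Big[\frac12,\frac52\Big].$$

On this event, $F_Y(x)$ has modulus $\Delta$ and makes an angle between $1/2$ and $5/2$ with $F_Y(y)$. Hence $|F_Y(x)-F_Y(y)|\ge\Delta\sin\frac12$.

*Case 2: $x$ is not growing at scale $\Delta$.* Put $t=K\Delta/2$. Then $N(x,t)\le16N(x,\Delta)$. Choose $j$ with $2^{j-1}\le N(x,\Delta)<2^j$. We have

$$\Pr[F_j(x)\le\Delta]\ge1-e^{-1/2},\qquad \Pr[F_j(x)\ge t]\ge(1-2^{-j})^{16\cdot2^j}\ge4^{-16}.$$

By domination, $d(x,y)\ge2t$, so the open balls of radius $t$ around $x$ and $y$ are disjoint. Therefore $\min\{F_j(x),t\}$ and $\min\{F_j(y),t\}$ are independent. Whatever the value of the second variable, one of the two displayed events makes them differ by at least $(t-\Delta)/2$. Truncation at $t$ does not increase differences, so $|F_j(x)-F_j(y)|\ge(t-\Delta)/2$ with probability at least $4^{-16}$. ∎

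## 6 Proof of Theorem 3.2

We first give an oracle that, for any labeling, finds either dominating lengths of small volume or a routable graph of large energy. We then choose labelings so that the second outcome can occur only $\widetilde O(1)$ times.

### 6.1 The Oracle

A *commodity* is a triple $(A_i,B_i,\pi_i)$, where $A_i,B_i\subseteq R$ are disjoint and nonempty and $\pi_i>0$ is a profit. The next lemma is proved in Appendix A.

**Lemma 6.1.** *Given $I$ commodities, with $I$ polynomially bounded, one can find in time $\widetilde O(mI^3)$, with high probability, one of the following.*

*(a) Graphs $H_i$, each with $\widetilde O(m)$ edges that all join $A_i$ to $B_i$, such that $\sum_iH_i$ is routable and $\sum_i\pi_i|H_i|\ge1$. Here $|H_i|$ is the total weight of $H_i$.*

*(b) Lengths $\ell$ with $\mathrm{vol}(\ell)\le3$ and $d_\ell(A_i,B_i)\ge\pi_i$ for all $i$.*

**Lemma 6.2.** *Let $v$ be a labeling with $\|v_x-v_y\|^2\le n$ for all terminals. Using $\widetilde O(r^{\varepsilon/3})$ samples and $\widetilde O(mr^\varepsilon)$ further time, one can find, with high probability, one of the following.*

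*(a) A routable graph $H$ with $\widetilde O(mr^{\varepsilon/3})$ edges and $\mathcal E_H(v)\ge8$.*

*(b) Lengths of volume $O(1/\varepsilon)$ that dominate $v$.*

*Proof.* For a large constant $C$, set

$$\tau^2=\tfrac\varepsilon3\ln r+\ln\ln n,\qquad P=\lceil Ce^{\tau^2}\ln n\rceil,\qquad\Lambda=2\ln(4Pr^2).$$

Then $P=\widetilde O(r^{\varepsilon/3})$ and $\Lambda/\tau^2=O(1/\varepsilon)$. A *trial* starts by drawing $P$ samples of $v$. Consider two events.

- $\mathcal L$: every pair of terminals has a sample $g$ with $\tau\|v_x-v_y\|\le|g(x)-g(y)|\le n$.
- $\mathcal U$: every pair and every sample satisfy $|g(x)-g(y)|^2\le\Lambda\|v_x-v_y\|^2$.

A standard Gaussian exceeds $\tau$ in absolute value with probability at least $e^{-\tau^2}/4$, and each difference $g(x)-g(y)$ has variance at most $n$. So $\mathcal L$ holds with high probability. A union bound gives $\Pr[\mathcal U]\ge3/4$.

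For each sample $g$ and each power of two $w\in[u(E)^{-1/2}/4,\,n]$, color each terminal $x$ by $\lfloor g(x)/w\rfloor\bmod8$. For each pair of occurring colors at cyclic distance at least two, create a commodity between the two color classes, with profit $w^2/(16\Lambda)$. This gives $I=\widetilde O(r^{\varepsilon/3})$ commodities with two properties:

- terminals on opposite sides of a commodity satisfy $|g(x)-g(y)|\ge w$;
- terminals with $2w\le|g(x)-g(y)|<4w$ lie on opposite sides of some commodity created for $(g,w)$.

Apply Lemma 6.1 to these commodities.

Suppose it returns lengths $\ell$, and assume $\mathcal L$. Consider terminals with $\|v_x-v_y\|^2\ge1/u(E)$. Take the sample provided by $\mathcal L$ and the value of $w$ from the second property, which lies in the allowed range because $\tau\ge1$. We get

$$d_\ell(x,y)\ge\frac{w^2}{16\Lambda}\ge\frac{\tau^2}{256\Lambda}\|v_x-v_y\|^2 .$$

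Hence the lengths $256\Lambda\tau^{-2}\ell_e+1/u(E)$ dominate $v$, the additive term covering all remaining pairs. Their volume is $O(1/\varepsilon)$, and we return them.

Suppose instead that it returns graphs $H_i$, and let $H=\sum_iH_i$. Under $\mathcal U$, each edge $xy$ of $H_i$ has $\|v_x-v_y\|^2\ge w^2/\Lambda=16\pi_i$, so $\mathcal E_H(v)\ge16$. We estimate $\mathcal E_H(v)$ from fresh samples as in Section 2.3. We return $H$ if the estimate is at least $8$, and otherwise start a new trial. With high probability, all estimates are accurate and $O(\log n)$ trials suffice. ∎

### 6.2 Choosing the Labeling

Let $T$ be the tree of Section 2.2, and let $n'$ be its number of nodes. We maintain a routable graph $X$ on $R$, initially empty, and the graph

$$M=T/\alpha+X$$

on the nodes of $T$. All matrices below act on the space orthogonal to the constant vectors, where $L_M$ is invertible. Fix an even integer $p\ge\log n'$ with $p=O(\log n)$, and put

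$$A=L_M^{-1/2}L_DL_M^{-1/2},\qquad\Psi(M)=\mathrm{tr}\,A^p.$$

Let $v^M$ be a labeling with Gram matrix $L_M^{-1/2}A^pL_M^{-1/2}/\Psi(M)$. Then $\mathcal E_M(v^M)=1$.

**Lemma 6.3.** *We have $\Psi(M)^{1/p}\ge1/(2\phi^*)$ and $\mathcal E_D(v^M)\ge1/(4\phi^*)$. Moreover, $\|v^M_x-v^M_y\|^2\le2h\alpha$ for all terminals.*

*Proof.* Let $S$ be a sparsest cut, and let $S'$ be its extension from Fact 2.2(a). Then $M(S')\le u(S)+X(S)\le2u(S)$ and $D(S')=D(S)$. So the largest eigenvalue $\mu$ of $A$ is at least $1/(2\phi^*)$. This proves the first bound.

For the second, the power mean inequality gives

$$\mathcal E_D(v^M)=\frac{\mathrm{tr}\,A^{p+1}}{\mathrm{tr}\,A^p}\ge\Big(\frac{\mathrm{tr}\,A^p}{n'}\Big)^{1/p}\ge\frac\mu2 .$$

For the third, apply Cauchy–Schwarz along the tree path from $x$ to $y$, and use $\mathcal E_T(v^M)\le\alpha$. ∎

**Lemma 6.4.** *Let $H$ be routable with $\mathcal E_H(v^M)\ge6$, and put $\eta=1/(2ph\alpha)$. Let $M'$ be obtained by replacing $X$ with the routable graph $(1-\eta)X+\eta H$. Then $\Psi(M')\le e^{-p\eta}\Psi(M)$.*

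*Proof.* Let $B=L_M^{-1/2}L_HL_M^{-1/2}$. By Fact 2.2(b), $B\preceq2h\alpha\,\mathrm{Id}$, so $p\eta B\preceq\mathrm{Id}$.

We have $L_{M'}\succeq(1-\eta)(L_M+\eta L_H)$, and $\Psi$ is nonincreasing in the semidefinite order. Together with the Lieb–Thirring inequality, this gives

$$\Psi(M')\le(1-\eta)^{-p}\,\mathrm{tr}\big(A(\mathrm{Id}+\eta B)^{-1}\big)^p\le e^{2p\eta}\,\mathrm{tr}\big(A^p(\mathrm{Id}+\eta B)^{-p}\big).$$

For $0\le pt\le1$ we have $(1+t)^{-p}\le1-pt/2$. Also, $\mathrm{tr}(A^pB)=\Psi(M)\,\mathcal E_H(v^M)\ge6\Psi(M)$. Therefore

$$\Psi(M')\le e^{2p\eta}(1-3p\eta)\Psi(M)\le e^{-p\eta}\Psi(M).\qquad∎$$

### 6.3 The Algorithm

*Proof of Theorem 3.2.* Write $L_M=\Gamma^\top\Gamma$, where $\Gamma$ is the weighted incidence matrix of $M$. For a standard Gaussian vector $\xi$ indexed by the edges of $M$, the vector

$$g=L_M^{-1}(L_DL_M^{-1})^{p/2}\,\Gamma^\top\xi\tag{4}$$

is a sample of $\sqrt{\Psi(M)}\,v^M$. It costs $O(p)$ Laplacian solves and multiplications by $L_D$. The algorithm repeats the following round.

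1. Estimate the energy on $M$ of the labeling sampled by (4). Rescale that labeling to obtain $v$ with $1/2\le\mathcal E_M(v)\le1$.
2. Apply Lemma 6.2 to $v$. If it returns lengths, output them together with the sampler for $v$.
3. Otherwise it returns a graph $H$. Replace $X$ by $(1-\eta)X+\eta H$.

Here $v$ is a multiple of $v^M$ by a factor in $[2^{-1/2},1]$. By Lemma 6.3, $\|v_x-v_y\|^2\le2h\alpha\le n$, so Lemma 6.2 applies. The same lemma gives $\mathcal E_D(v)\ge1/(8\phi^*)$. Hence any output satisfies both claims of the theorem.

In step 3 we have $\mathcal E_H(v^M)\ge\mathcal E_H(v)\ge8$. By Lemma 6.4, the quantity $\Psi(M)^{1/p}$ decreases by a factor of at least $e^{\eta}$. Initially it is at most $n^{O(1)}$, since the weights of $T$ are at least one and the demands are polynomially bounded. It always stays above $1/(2\phi^*)\ge n^{-O(1)}$. So there are $O(\eta^{-1}\log n)=\widetilde O(1)$ rounds.

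It follows that $M$ always has $\widetilde O(mr^{\varepsilon/3})$ edges, and a sample costs $\widetilde O(mr^{\varepsilon/3}+k)$. Each round, and hence the whole algorithm, takes time $\widetilde O((m+k)r^\varepsilon)$.

It remains to account for inexact solves. In each round we fix the matrix $Z$ of Section 2.3 and use it in place of $L_M^{-1}$ in (4). The samples remain exactly Gaussian. Their covariance, conjugated by $L_M^{1/2}$, differs from $A^p$ by $O(p\delta)\mu^p$ in operator norm. For a small enough inverse polynomial $\delta$, the normalized energies used above change by $o(1)$, and $\mathcal E_D$ changes by a factor $1\pm o(1)$. The gap between the thresholds $8$ and $6$ absorbs this. ∎

## A Appendix to Section 6

### A.1 Proof of Lemma 6.1

*Proof.* For a flow $\varphi$, let $\varphi(S)$ be its net flow out of $S$.

First apply Theorem 2.1(ii) to each commodity. This gives a flow and a cut $C_i$ with $A_i\subseteq C_i\subseteq V\setminus B_i$. If one of these flows has value at least $1/\pi_i$, we pass it to the last paragraph of the proof. So assume that $\pi_iu(C_i)\le2$ for all $i$.

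For each $i$, contract $A_i\cup B_i$ to one vertex and apply Theorem 2.1(i). Complement the sets that contain the contracted vertex. We get a family $\mathcal S_i$ of subsets of $V\setminus(A_i\cup B_i)$. Put

$$\rho_i(\varphi)=\max_{S\in\mathcal S_i}\frac{|\varphi(S)|}{u(S)}.$$

By adding a flow of congestion at most $\alpha\rho_i(\varphi)$, we can make any $\varphi$ satisfy conservation outside $A_i\cup B_i$. If $A_i\cup B_i=V$, there is nothing to correct, and we take $\rho_i=0$ and omit the sum in the definition of $f_i$ below.

For each $i$, maintain a distribution $\omega_i$ on the pairs $(S,\sigma)\in\mathcal S_i\times\{\pm1\}$ by multiplicative weights. In each iteration, define

$$f_i=\pi_i\mathbf 1_{C_i}-4\alpha\sum_{S,\sigma}\omega_i(S,\sigma)\frac{\sigma\mathbf 1_S}{u(S)},\qquad\ell_{zz'}=\max_i|f_i(z)-f_i(z')|.$$

Since $f_i$ equals $\pi_i$ on $A_i$ and $0$ on $B_i$, we have $d_\ell(A_i,B_i)\ge\pi_i$. If $\mathrm{vol}(\ell)\le3$, return $\ell$.

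Otherwise, assign each edge $e$ to a commodity $i$ that attains the maximum. Send $u_e$ units of that commodity across $e$, in the direction in which $f_i$ decreases. The resulting flows $\varphi_i$ jointly respect the capacities, and

$$\sum_i\Big(\pi_i\varphi_i(C_i)-4\alpha\sum_{S,\sigma}\omega_i(S,\sigma)\frac{\sigma\varphi_i(S)}{u(S)}\Big)=\mathrm{vol}(\ell)>3.$$

Update $\omega_i$ with the gains $\sigma\varphi_i(S)/u(S)\in[-1,1]$. The laminar structure lets us perform an iteration in time $\widetilde O(mI)$.

After $O(\alpha^2I^2\log n)$ iterations, the average regret of each $\omega_i$ is at most $1/(4\alpha I)$. So the averaged flows $\bar\varphi_i$ satisfy

$$\sum_i\big(\pi_i\bar\varphi_i(C_i)-4\alpha\rho_i(\bar\varphi_i)\big)\ge2 .$$

Restore conservation for each $\bar\varphi_i$ by adding a flow of congestion $\kappa_i\le\alpha\rho_i(\bar\varphi_i)$. The value of the corrected flow equals its net flow across $C_i$, so the correction lowers its profit by at most $\pi_i\kappa_iu(C_i)\le2\kappa_i$. The total profit is therefore at least $2+2\sum_i\kappa_i$, while the joint congestion is at most $1+\sum_i\kappa_i$. Dividing all flows by the latter quantity gives feasible flows with total profit at least $1$.

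Finally, decompose each flow into paths and cycles. Dynamic trees [26] list the endpoints and weights of the paths in time $\widetilde O(m)$ per commodity. Let $H_i$ consist of the endpoint pairs of the paths from $A_i$ to $B_i$. Their total weight is at least the value of the flow, which gives outcome (a). ∎
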